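# The random-cluster model mixes rapidly on every graph for 1 ≤ q ≤ 2

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Glauber dynamics for the random-cluster model with cluster weight $1\le q\le 2$ mixes in $O(m^2\log m)$ steps on every graph with $m$ edges, for all edge parameters. This gives a fully polynomial randomised approximation scheme (FPRAS) for the Tutte polynomial when $1<q<2$, the last unclassified part of the ferromagnetic quadrant. In the same range we give an FPRAS for connection probabilities of any fixed number of vertices. We also prove the Simon–Lieb inequality there, confirming a conjecture of Grimmett. All the results come from a one-edge expansion with coefficients $q-1$ and $2-q$.

## 1. Introduction

Let $G=(V,E)$ be a loopless multigraph with $n$ vertices and $m\ge1$ edges. Given $q>0$ and parameters $p_e\in(0,1)$, the random-cluster measure is

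$$
\phi(\omega)=\frac1Z\,q^{\kappa(\omega)}\prod_{e\in\omega}p_e\prod_{e\in E\setminus\omega}(1-p_e),\qquad \omega\subseteq E .
$$

Edges of $\omega$ are *open*, the components of $(V,\omega)$ are *clusters*, and $\kappa(\omega)$ is the number of clusters. We write $x\leftrightarrow y$ if $x$ and $y$ lie in the same cluster. The case $q=1$ is percolation. The case $q=2$ is the ferromagnetic Ising model, where $\phi(x\leftrightarrow y)$ is the covariance of the spins at $x$ and $y$.

A step of *Glauber dynamics* picks a uniformly random edge and resamples its state conditionally on all the others. Let $t_{\rm mix}(\varepsilon)$ be the number of steps needed to come within total variation distance $\varepsilon$ of $\phi$ from the worst initial state.

### Previous results

**Partition function.** Jerrum and Sinclair [JS93] gave an FPRAS for $q=2$. Anari, Liu, Oveis Gharan and Vinzant [ALOV19] gave one for $0<q<1$, and $q=1$ is trivial. Goldberg and Jerrum [GJ12] proved that for every $q>2$ the problem is as hard as #BIS, the problem of approximately counting independent sets in bipartite graphs. The interval $1<q<2$ has remained open. The best general algorithm we know of takes time $\exp(\widetilde O(m^{1/3}))$ [BIS26].

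**Mixing.** For $q=2$, Guo and Jerrum [GuJ18] proved polynomial mixing on all graphs. Feng, Guo and Zhang [FGZ26] improved the bound to $\lceil 2nm\log(2m/\varepsilon)\rceil$. For every $q>2$, mixing can take time $\exp(\Omega(\sqrt n))$ on the complete graph [BS15]. For $1<q<2$, polynomial bounds were known only for special graphs or restricted edge parameters.

**Correlations.** Connection probabilities can be exponentially small, so sampling alone does not approximate them multiplicatively. Goldberg and Jerrum [GJ19] gave an FPRAS for $\phi(x\leftrightarrow y)$ at $q=2$. Feng, Fu and Guo [FFG26] gave one at $q=1$, where the problem is two-terminal reliability; see also Chen and Liu [CL26]. Simon's inequality [S80, L80] was likewise known for $q=1$ and $q=2$. Grimmett [G07] conjectured it for all $q\in[1,2]$.

### New results

**Theorem 1 (mixing).** Let $1\le q\le2$ and $\Lambda=1+(q-1)\sum_e p_e\le m+1$. For every graph, all edge parameters and all $\varepsilon\in(0,1)$,

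$$
t_{\rm mix}(\varepsilon)\le\big\lceil m\Lambda\ln(m/\varepsilon)\big\rceil .
$$

Also $t_{\rm mix}(\varepsilon)=O\big(nm\log^2(2m/\varepsilon)\big)$, with an absolute implied constant.

In the algorithmic statements, $q$ and the $p_e$ are rational inputs written in binary.

**Theorem 2 (sampling and counting).** For $1\le q\le 2$, one can sample exactly from $\phi$ in expected polynomial time, and there is an FPRAS for $Z$.

For $X,Y>1$, put $q=(X-1)(Y-1)$ and $p_e=1-1/Y$. The Tutte polynomial is then $T_G(X,Y)=(X-1)^{-\kappa(E)}(Y-1)^{-n}Y^mZ$. Together with [ALOV19] and [GJ12], Theorem 2 completes the classification of the ferromagnetic quadrant:

> At a rational point with $X,Y>1$, the Tutte polynomial has an FPRAS if $(X-1)(Y-1)\le2$, and is #BIS-hard to approximate otherwise.

A *$k$-terminal connection event* is specified by a set $K$ of at most $k$ vertices and a family $\mathcal P$ of partitions of $K$ that is closed under merging blocks. It is the event that the partition of $K$ induced by the clusters belongs to $\mathcal P$. Examples are $\{x\leftrightarrow y\}$ and the event that all of $K$ lies in one cluster.

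**Theorem 3 (correlations).** For each fixed $k$, there is an FPRAS for the probability of a $k$-terminal connection event when $1\le q\le2$.

This includes the FPRAS result of [GJ19] and, with a larger running time, the undirected case of [FFG26]. At $q=1$ it gives an FPRAS for $k$-terminal reliability for every fixed $k$. For unbounded $k$ the problem is NP-hard, since very small $p_e$ encode the Steiner tree problem.

For $F\subseteq E$, let $\phi_F$ be the random-cluster measure on $(V,F)$ with the same parameters.

**Theorem 4 (Simon–Lieb inequality).** Let $1\le q\le2$. Suppose that $W\subseteq V\setminus\{x\}$ meets every path from $x$ to $y$. Let $U$ be the vertex set of the component of $x$ in $G-W$, and let $E_0$ be the set of edges with an endpoint in $U$. Then

$$
\phi(x\leftrightarrow y)\le\sum_{w\in W}\phi_{E_0}(x\leftrightarrow w)\,\phi(w\leftrightarrow y)\le\sum_{w\in W}\phi(x\leftrightarrow w)\,\phi(w\leftrightarrow y).
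$$

### Method

The algorithms above for $q=2$ are analysed using even subgraphs, a representation specific to that value. We replace it by an expansion (Lemma 5) that follows a connection from $x$ to $y$ one edge at a time. It interpolates between depth-first exploration at $q=1$ and a backbone expansion of the kind introduced by Aizenman [A82] at $q=2$. The expansion has nonnegative coefficients for $1\le q\le2$. It also involves only subgraphs, and no contractions, so monotonicity always applies in the same direction.

From it we derive the central estimate, a covariance inequality (Theorem 6). To pass from that inequality to mixing, we use the edge-count argument that Feng, Guo and Zhang [FGZ26] introduced for $q=2$.

## 2. A one-edge expansion

From now on $1\le q\le2$. We write $\phi_F[g]$ for expectation and $\phi_F[g;\mathcal A]=\phi_F[g\mathbf 1_{\mathcal A}]$. We abbreviate $\omega\cup\{e\}$ and $\omega\setminus\{e\}$ to $\omega+e$ and $\omega-e$, and put $\nabla_eg(\omega)=g(\omega+e)-g(\omega-e)$. "Increasing" and "decreasing" are meant weakly, with respect to inclusion.

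Let $C_v(\omega)$ be the vertex set of the cluster of $v$, and $O_v(\omega)$ its set of open edges. For an edge $f$, the event $v\leftrightarrow f$ means $f\in O_v$. For a set $T$ of vertices and edges, $v\leftrightarrow T$ means that $v$ is connected to *every* member of $T$. Put $\tau_F(v,T)=\phi_F(v\leftrightarrow T)$ and $\tau=\tau_E$. For $C\subseteq V$, let $F\ominus C$ be the set of edges of $F$ with no endpoint in $C$.

We use three standard facts, valid for $q\ge1$ and edge-dependent parameters [G06, Chapter 3].

- **(F1) FKG inequality.** If $g$ and $h$ are increasing, then $\phi_F[gh]\ge\phi_F[g]\phi_F[h]$.
- **(F2) Monotonicity.** If $F'\subseteq F$ and $g$ is increasing, then $\phi_{F'}[g]\le\phi_F[g]$. This follows from (F1), because $\phi_{F'}$ is $\phi_F$ conditioned on a decreasing event.
- **(F3) Removing a cluster.** Under $\phi_F$, conditionally on $O_v$ (which determines $C_v$), the configuration $\omega\setminus O_v$ has law $\phi_{F\ominus C_v}$.

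Define

$$
t_e=\frac{p_e}{p_e+q(1-p_e)} .
$$

Then $p_e/q\le t_e\le p_e$ and $1-t_e\le q(1-p_e)$. In terms of the cycle rank $c(\omega)=|\omega|-n+\kappa(\omega)$,

$$
\phi_F(\omega)=\frac1{z_F}\,q^{c(\omega)}\prod_{e\in\omega}t_e\prod_{e\in F\setminus\omega}(1-t_e),
\qquad
Z=z_E\,q^n\prod_{e\in E}\Big(1-p_e+\frac{p_e}q\Big),
\tag{1}
$$

where $z_F$ is the normalising constant and $z_\emptyset=1$.

**Notation for one edge.** Given $e=xu\in F$, write

$$
t=t_e,\qquad \psi=\phi_{F-e},\qquad \rho=z_{F-e}/z_F .
$$

For a function $g$ on $2^F$ and $\xi\subseteq F-e$, write

$$
g^+(\xi)=g(\xi+e),\qquad \bar g(\xi)=(1-t)g(\xi)+t\,g(\xi+e).
$$

By (1),

$$
\phi_F(\xi)=\rho(1-t)\psi(\xi),\qquad
\phi_F(\xi+e)=\rho\,t\,q^{\mathbf 1\{x\leftrightarrow u\text{ in }\xi\}}\psi(\xi).
\tag{2}
$$

Summing over $\xi$ gives $1/\rho=1+t(q-1)\tau_{F-e}(x,u)$.

Let $R_e(\omega)$ be $1/q$ if $e$ lies on an open cycle, and $1$ otherwise. Then (2) gives $\phi_F[R_eg]=\rho\,\psi[\bar g]$. Since $R_e$ is decreasing, (F1) yields

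$$
\phi_F[R_e]=\rho,\qquad\text{and}\qquad \psi[\bar g]\le\phi_F[g]\quad\text{for increasing }g .
\tag{3}
$$

**Lemma 5.** Let $e=xu\in F$, and let $T$ be a nonempty set of vertices and edges with $e\notin T$. On $2^{F-e}$ define

$$
a=(q-1)+(2-q)\,\mathbf 1\{x\not\leftrightarrow u\}.
$$

For every function $g$ on $2^F$,

$$
\begin{aligned}
\phi_F[g;\,x\leftrightarrow T]={}&\rho\,\psi[\bar g;\,x\leftrightarrow T]+\rho t\,\psi[a\,g^+;\,u\leftrightarrow T]\\
&+\rho t\sum_{\emptyset\ne S\subsetneq T}\psi[g^+;\,x\not\leftrightarrow u,\ x\leftrightarrow S,\ u\leftrightarrow T\setminus S].
\end{aligned}
\tag{4}
$$

The last sum is empty when $|T|=1$.

*Proof.* For $\xi\subseteq F-e$ we claim that

$$
\begin{aligned}
q^{\mathbf 1\{x\leftrightarrow u\}}\,\mathbf 1\{x\leftrightarrow T\text{ in }\xi+e\}
={}&\mathbf 1\{x\leftrightarrow T\}+a\,\mathbf 1\{u\leftrightarrow T\}\\
&+\sum_{\emptyset\ne S\subsetneq T}\mathbf 1\{x\not\leftrightarrow u,\ x\leftrightarrow S,\ u\leftrightarrow T\setminus S\},
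\end{aligned}
$$

where unmarked connections are in $\xi$. If $x\leftrightarrow u$, then $a=q-1$ and both sides equal $q\,\mathbf 1\{x\leftrightarrow T\}$. Otherwise $a=1$, and the right side lists the mutually exclusive ways of distributing $T$ between the clusters of $x$ and $u$. This proves the claim.

Multiply by $\rho t\,\psi(\xi)g^+(\xi)$ and sum over $\xi$. By (2), this gives the contribution to the left side of (4) from configurations with $e$ open. Those with $e$ closed contribute $\rho(1-t)\psi[g;\,x\leftrightarrow T]$. Adding the two proves (4). ∎

## 3. The covariance inequality

**Theorem 6.** For every $F\subseteq E$, all vertices $x,y$, and every increasing $g:2^F\to\mathbb R$,

$$
\operatorname{Cov}_{\phi_F}\big(g,\mathbf 1\{x\leftrightarrow y\}\big)\le\sum_{f\in F}(1-t_f)\,\phi_F[\nabla_fg;\,x\leftrightarrow f].
\tag{5}
$$

*Proof.* We use induction on $|F|$, for all $x,y,g$ simultaneously. If no edge of $F$ meets $x$, the indicator is constant and (5) holds. Otherwise choose $e=xu\in F$ and use the one-edge notation.

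Subtracting a constant from $g$, assume that $\phi_F[g]=0$. The functions $\bar g$ and $g^+$ are increasing, and $\psi[\bar g]\le0$ by (3). By Lemma 5, the left side of (5) equals

$$
\rho\,\psi[\bar g;\,x\leftrightarrow y]+\rho t\,\psi[a\,g^+;\,u\leftrightarrow y].
\tag{6}
$$

All sums over $f$ below range over $F-e$.

**The first term.** The induction hypothesis for $F-e$, together with $\psi[\bar g]\le0$, gives

$$
\psi[\bar g;\,x\leftrightarrow y]\le\sum_f(1-t_f)\,\psi[\nabla_f\bar g;\,x\leftrightarrow f].
\tag{7}
$$

**The second term.** Consider the two functions $b=1$ and $b=\mathbf 1\{x\not\leftrightarrow u\}$. We show that for each there is a decreasing function $h:2^{F-e}\to[0,1]$ with

$$
\psi[b\,g^+;\,u\leftrightarrow y]\le\psi[h\,g^+]+\sum_f(1-t_f)\,\psi[b\,\nabla_fg^+;\,u\leftrightarrow f].
\tag{8}
$$

For $b=1$, take the constant $h=\tau_{F-e}(u,y)$. Then (8) is the induction hypothesis for $F-e$, the vertices $u,y$ and the function $g^+$.

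For $b=\mathbf 1\{x\not\leftrightarrow u\}$, take

$$
h(\xi)=\mathbf 1\{u\notin C_x(\xi)\}\;\tau_{F\ominus C_x(\xi)}(u,y).
$$

Enlarging $\xi$ enlarges $C_x(\xi)$, so $h$ is decreasing by (F2).

Condition on $O_x=O$, and let $C$ be the corresponding vertex set $C_x$. If $u\in C$, both $b$ and $h$ vanish. Suppose $u\notin C$. Since $x\in C$, we have $(F-e)\ominus C=F\ominus C$, so (F3) gives $\xi=O\cup\zeta$ with $\zeta\sim\phi_{F\ominus C}$. The cluster of $u$ is the same in $\xi$ and in $\zeta$. Apply the induction hypothesis to $F\ominus C$, the vertices $u,y$ and the increasing function $\zeta\mapsto g^+(O\cup\zeta)$:

$$
\psi[g^+;\,u\leftrightarrow y\mid O]\le\tau_{F\ominus C}(u,y)\,\psi[g^+\mid O]+\sum_f(1-t_f)\,\psi[\nabla_fg^+;\,u\leftrightarrow f\mid O].
$$

Here the terms with $f\notin F\ominus C$ are zero. Averaging over $O$ proves (8).

Because $1\le q\le2$, the function $a$ is a convex combination of these two choices of $b$, with coefficients $q-1$ and $2-q$. So (8) also holds for $b=a$, with some decreasing $h$ taking values in $[0,1]$.

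Now $g^+=\bar g+(1-t)\nabla_eg$. By (F1), $\psi[h\bar g]\le\psi[h]\psi[\bar g]\le0$. Since $h\le1$ and $\nabla_eg\ge0$, it follows that

$$
\psi[h\,g^+]\le(1-t)\,\psi[\nabla_eg].
\tag{9}
$$

**Combining the terms.** By (7), (8) and (9), the expression (6) is at most

$$
(1-t)\,\rho t\,\psi[\nabla_eg]+\sum_f(1-t_f)\Big(\rho\,\psi[\nabla_f\bar g;\,x\leftrightarrow f]+\rho t\,\psi[a\,\nabla_fg^+;\,u\leftrightarrow f]\Big).
$$

Lemma 5, applied to the function $\nabla_fg$ with $T=\{f\}$, shows that the large bracket equals $\phi_F[\nabla_fg;\,x\leftrightarrow f]$. Finally, $x\leftrightarrow e$ is the event that $e$ is open, so (2) gives $\rho t\,\psi[\nabla_eg]\le\phi_F[\nabla_eg;\,x\leftrightarrow e]$. This proves (5). ∎

## 4. Proof of Theorem 1

Write $\omega_e=\mathbf 1\{e\in\omega\}$ and $M(\omega)=|\omega|$. Let $I_e$ be the indicator that the endpoints of $e$ are connected in $\omega$. Covariances in this section are under $\phi$.

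Let $\pi_e(\omega)$ be the conditional probability that $e$ is open given the other edges. It equals $p_e$ if the endpoints of $e$ are connected in $\omega-e$, and $t_e$ otherwise. Define

$$
D_e(g)=\phi\big[\pi_e(1-\pi_e)\nabla_eg\big]=\phi\big[g\,(\omega_e-\pi_e)\big],\qquad D(g)=\sum_eD_e(g).
$$

**Lemma 7.** For increasing $g$,

$$
\operatorname{Cov}(g,I_e)\le q\,D(g)\quad\text{for every }e,
\tag{10}
$$

$$
\operatorname{Cov}(g,M)\le D(g)+\frac{q-1}{q}\sum_ep_e\operatorname{Cov}(g,I_e).
\tag{11}
$$

In particular, $\operatorname{Cov}(g,M)\le\Lambda D(g)$.

*Proof.* The event $x\leftrightarrow f$ requires $f$ to be open, and $\nabla_fg\ge0$ does not depend on $\omega_f$. Hence $\phi[\nabla_fg;\,x\leftrightarrow f]\le\phi[\pi_f\nabla_fg]$. Also $1-t_f\le q(1-p_f)\le q(1-\pi_f)$. So (10) follows from Theorem 6.

For (11), put $\alpha=p_e(q-1)/q$ and $J=\omega_e-\alpha I_e$. The conditional mean of $J$ given the other edges is either $p_e-\alpha$ or $t_e(1-\alpha)$, and both equal $p_e/q$. As this mean is constant, the law of total covariance gives

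$$
\operatorname{Cov}(g,J)=\phi\big[\pi_e(1-\pi_e)\,\nabla_eg\,\nabla_eJ\big]\le D_e(g),
$$

using $\nabla_eJ\le1$. Sum over $e$. ∎

**The first bound.** This step follows [FGZ26]. Let $P$ be the transition operator of Glauber dynamics; it is self-adjoint in $L^2(\phi)$. Couple the chains from all initial states by using the same edge $e$ and the same uniform variable in $[0,1]$ at each step. The edge is opened if the variable is at most $\pi_e$, and closed otherwise. Since $\pi_e$ is increasing, this coupling preserves inclusion. Consequently $P$ maps increasing functions to increasing functions.

Let $X_j^+$ and $X_j^-$ be the chains started from $E$ and $\emptyset$, and put $\Delta_j=\mathbb E|X_j^+\setminus X_j^-|$. Every other chain, including a stationary one, lies between these two. So the distance to stationarity at time $j$ is at most $\Pr(X_j^+\ne X_j^-)\le\Delta_j$.

Set

$$
\gamma_0=\frac{\mathbf 1\{\omega=E\}}{\phi(\omega=E)}-\frac{\mathbf 1\{\omega=\emptyset\}}{\phi(\omega=\emptyset)},\qquad \gamma_j=P^j\gamma_0 .
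$$

Each $\gamma_j$ is increasing and has mean zero. By self-adjointness, for every function $H$,

$$
\operatorname{Cov}(\gamma_j,H)=\phi[\gamma_0\,P^jH]=\mathbb E H(X_j^+)-\mathbb E H(X_j^-).
\tag{12}
$$

Thus $\Delta_j=\operatorname{Cov}(\gamma_j,M)$. Since $M-PM=\frac1m\sum_e(\omega_e-\pi_e)$,

$$
\Delta_j-\Delta_{j+1}=\phi[\gamma_j(M-PM)]=D(\gamma_j)/m .
\tag{13}
$$

Lemma 7 now gives $\Delta_{j+1}\le(1-\frac1{m\Lambda})\Delta_j$. As $\Delta_0=m$,

$$
\Pr(X_j^+\ne X_j^-)\le m\exp\big(-j/(m\Lambda)\big),
\tag{14}
$$

which proves the first bound.

**The second bound.** We treat edges with highly connected endpoints separately, in the spirit of the sparsification in [FGZ26]. Let $r=\lceil\log_2(2m/\varepsilon)\rceil$, and let $\beta$ be independent percolation with edge probabilities $t_e/r$. Call $e$ *weak* if its endpoints are disconnected under $\beta$ with probability more than $1/2$.

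Under $\beta$, a weak edge is a bridge of the open subgraph with probability at least $t_e/(2r)$. There are never more than $n-1$ bridges. Since $p_e\le2t_e$,

$$
\sum_{e\text{ weak}}p_e\le4r(n-1).
$$

Now suppose that $e$ is not weak. Percolation with probabilities $(t_f)$ dominates the union of $r$ independent copies of $\beta$, so it disconnects the endpoints of $e$ with probability at most $2^{-r}$. Conditionally on any sequence of updated edges that includes every edge, $X_j^-$ dominates percolation with probabilities $(t_f)$, because $\pi_f\ge t_f$. Therefore, by (12),

$$
\operatorname{Cov}(\gamma_j,I_e)\le\Pr\big(I_e(X_j^-)=0\big)\le2^{-r}+m\exp(-j/m)\le\varepsilon/m
$$

for all $j\ge j_0=\lceil m\ln(2m^2/\varepsilon)\rceil$.

Use this bound in (11) for the edges that are not weak, and use (10) for the weak ones. For $j\ge j_0$ we get $\Delta_j\le4rn\,D(\gamma_j)+\varepsilon/2$. By (13),

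$$
\Delta_{j+1}-\frac\varepsilon2\le\Big(1-\frac1{4rnm}\Big)\Big(\Delta_j-\frac\varepsilon2\Big).
$$

Hence $\Delta_j\le\varepsilon$ once $j\ge j_0+4rnm\ln(2m/\varepsilon)$. ∎

## 5. Proof of Theorem 2

Monotone coupling from the past [PW96] produces an exact stationary sample. Its expected number of updates is at most a constant times the expected meeting time of the top and bottom chains. By (14), this is $O(m^2\log(2m))$. An update needs one connectivity test and one comparison of a uniform variable with a rational, which takes expected polynomial time using random bits. So we can sample exactly from $\phi_F$, for any $F\subseteq E$, in expected polynomial time.

Order the edges as $e_1,\dots,e_m$ and let $F_i=\{e_1,\dots,e_i\}$. By (3),

$$
\frac1{z_E}=\prod_{i=1}^m\frac{z_{F_{i-1}}}{z_{F_i}}=\prod_{i=1}^m\phi_{F_i}[R_{e_i}].
$$

Each $R_{e_i}$ lies in $[1/2,1]$, so its variance is at most a quarter of its squared mean. Estimate each factor independently by an average of $N$ samples. The product of the estimates is unbiased and has relative variance at most $(1+\frac1{4N})^m-1$.

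With $N=O(m/\varepsilon^2)$, Chebyshev's inequality and (1) give $Z$ to relative error $\varepsilon$ with probability at least $7/8$. Stopping the algorithm at eight times the bound on its expected running time gives an FPRAS, with success probability at least $3/4$. ∎

## 6. Proof of Theorem 4

For $e=vu\in F$ and any vertex $w$, Lemma 5 with $g=1$ and (F3) give

$$
\tau_F(v,w)=\rho\Big(\tau_{F-e}(v,w)+t(q-1)\,\tau_{F-e}(u,w)+t(2-q)\,\phi_{F-e}\big[\tau_{F\ominus C_v}(u,w);\,u\notin C_v\big]\Big).
\tag{15}
$$

Put $L_F(v)=\sum_{w\in W}\tau_{F\cap E_0}(v,w)\,\tau(w,y)$. We prove by induction on $|F|$ that $\tau_F(v,y)\le L_F(v)$ for all $v\in U\cup W$.

If $v\in W$, the term $w=v$ suffices by (F2). If $v\in U$ meets no edge of $F$, then $\tau_F(v,y)=0$, since $y\notin U$. Otherwise choose $e=vu\in F$. Then $e\in E_0$ and $u\in U\cup W$. By (15) and the induction hypothesis,

$$
\tau_F(v,y)\le\rho\Big(L_{F-e}(v)+t(q-1)L_{F-e}(u)+t(2-q)\,\phi_{F-e}\big[L_{F\ominus C_v}(u);\,u\notin C_v\big]\Big).
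$$

Replace $F$ by $F\cap E_0$ throughout the right side. This cannot decrease it:

- The functions $L$ are unchanged.
- The factor $\rho=1/(1+t(q-1)\tau_{F-e}(v,u))$ can only increase, by (F2).
- The expectation can only increase, by (F2), since its integrand is decreasing.

By (15) for $F\cap E_0$ and linearity, the resulting expression equals $L_F(v)$. This completes the induction. Taking $F=E$ and $v=x$ gives the first inequality of the theorem, and (F2) gives the second. ∎

## 7. Proof of Theorem 3

We read Lemma 5 as the transition rule of a weighted walk, and simulate the walk with a population of particles that is resampled separately at each vertex. Resampling is a standard idea; see Aldous and Vazirani [AV94]. For $q=1$, Feng, Fu and Guo [FFG26] use sample pools at vertices with a martingale analysis related to the one below.

### 7.1 The walk

Fix an order on $E$ and a source vertex $x$. A *state* is a triple $s=(F,v,A)$. Here $F\subseteq E$ is the set of unexplored edges, $v\in V$ is the *head*, and $A\subseteq E\setminus F$ is the set of edges already declared open. The initial state is $s_0=(E,x,\emptyset)$.

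We define a nonnegative kernel $Q$ by its action on functions $H$ of states. If no edge of $F$ meets $v$, call $s$ *final* and set $QH(s)=H(s)$. Otherwise let $e=vu$ be the first such edge, and set

$$
\begin{aligned}
QH(s)=\rho\Big(&(1-t)\,H(F-e,v,A)+t\,H(F-e,v,A+e)\\
&+t(q-1)\,H(F-e,u,A+e)\\
&+t(2-q)\,\psi\big[H(F\ominus C_v,\,u,\,(A\cup O_v)+e);\ u\notin C_v\big]\Big).
\end{aligned}
\tag{16}
$$

Each step from a non-final state removes an edge, so every state reachable in $m$ steps is final.

For a nonempty set $T\subseteq V$ and a function $g$ on $2^E$, put

$$
H_{T,g}(s)=\phi_F[g(A\cup\cdot);\,v\leftrightarrow T].
$$

Lemma 5 and (F3) say that

$$
H_{T,g}=QH_{T,g}+\sum_{\emptyset\ne S\subsetneq T}\sigma_S ,
\tag{17}
$$

where $\sigma_S$ vanishes at final states and otherwise is

$$
\sigma_S(s)=\rho t\,\psi\big[g((A+e)\cup\cdot);\ v\not\leftrightarrow u,\ v\leftrightarrow S,\ u\leftrightarrow T\setminus S\big].
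$$

In particular, the function $h_y(s)=\tau_F(v,y)$ satisfies

$$
Qh_y=h_y,\qquad \mathbf 1\{v=y\}\le h_y(s)\le\tau(v,y).
\tag{18}
$$

We also need two consequences of (F1). For $e=vu$ and any $S\subseteq T$, with the convention $\tau(v,\emptyset)=1$,

$$
\tau(x,v)\,\tau(v,T)\le\tau(x,T),\qquad t_e\,\tau(v,S)\,\tau(u,T\setminus S)\le\tau(v,T).
\tag{19}
$$

The second inequality uses $t_e\le\phi(e\text{ is open})$.

### 7.2 The particle system

For non-final $s$, draw $\omega\sim\phi_F$ and $\xi\sim\psi$ independently, using Theorem 2. In (16), replace $\rho$ by $R_e(\omega)$, and replace the $\psi$-expectation by the value of its integrand at $\xi$. This defines a random measure $\widehat Q(s,\cdot)$ with at most four atoms. For final $s$, let $\widehat Q(s,\cdot)=\delta_s$.

By (3), $\mathbb E\,\widehat Q=Q$. For non-final $s$, (18) gives $\widehat Qh_y(s)\le\tau(v,y)+t\,\tau(u,y)$. So by (19), in all cases,

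$$
0\le\widehat Qh_y(s)\le2\,\tau(v,y).
\tag{20}
$$

Let $N=2nm$ and $\eta_0=\delta_{s_0}$. Given the measure $\eta_j$, let $\mu_j(v)$ be its total mass on states with head $v$. To *draw from $\eta_j$ at $v$* means to choose one of these states with probability proportional to its mass. For each $v$ with $\mu_j(v)>0$, make $N$ independent draws $s_{v,1},\dots,s_{v,N}$ and set

$$
\eta_{j+1}=\sum_v\frac{\mu_j(v)}N\sum_{i=1}^N\widehat Q(s_{v,i},\cdot),
$$

using independent copies of $\widehat Q$. Each $\eta_j$ has at most $4nN$ atoms, and $\mathbb E\,\eta_j=Q^j(s_0,\cdot)$.

**Lemma 8.** For $j\le m$ and every vertex $y$, we have $\mathbb E[\mu_j(y)^2]\le2\,\tau(x,y)^2$.

*Proof.* Let $B_j(y)=\sum_s\eta_j(s)h_y(s)$. By (18), this is a martingale with $B_0(y)=\tau(x,y)$, and $\mu_j(y)\le B_j(y)$. A variable with values in $[0,2c]$ has variance at most $c^2$. So (20) and conditional independence give

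$$
\mathbb E[B_{j+1}(y)^2]\le\mathbb E[B_j(y)^2]+\frac1N\sum_v\mathbb E[B_j(v)^2]\,\tau(v,y)^2 .
$$

By (19) and induction on $j$, for all $y$ simultaneously, $\mathbb E[B_j(y)^2]\le(1+n/N)^j\,\tau(x,y)^2$. Finally, $(1+n/N)^m\le\exp(1/2)<2$. ∎

At a final state, $h_y(s)=\mathbf 1\{v=y\}$. Hence $\mu_m(y)=B_m(y)$ is an unbiased estimator of $\phi(x\leftrightarrow y)$ with relative variance at most $1$. This already gives the FPRAS for two terminals.

### 7.3 More terminals

A *weighted sample for $(F,v,T)$* is a random pair $(Y,\omega)$, with $Y\ge0$ and $\omega\subseteq F$, such that

$$
\mathbb E[Yg(\omega)]=\phi_F[g;\,v\leftrightarrow T]\ \text{ for all }g,\qquad \mathbb E[Y^2]\le2\,\tau_F(v,T)^2 .
$$

When $Y=0$, the value of $\omega$ is irrelevant.

**Lemma 9.** For each fixed $k$, weighted samples with $T\subseteq V$ and $1\le|T|\le k$ can be generated in expected polynomial time.

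*Proof.* We use induction on $|T|$, over all graphs. Edgeless graphs are trivial, and after renaming we may take the triple to be $(E,x,T)$. Run the particle system for $m$ steps.

Suppose $T=\{y\}$. Put $Y=\mu_m(y)$. If $Y>0$, draw $(F,y,A)$ from $\eta_m$ at $y$, draw $\zeta\sim\phi_F$, and put $\omega=A\cup\zeta$. All states of $\eta_m$ are final, so (17) gives

$$
\mathbb E[Yg(\omega)]=Q^mH_{T,g}(s_0)=H_{T,g}(s_0)=\phi[g;\,x\leftrightarrow y].
$$

Lemma 8 gives the bound on the second moment.

Now suppose $|T|\ge2$. Then $H_{T,g}$ vanishes at final states, so iterating (17) gives

$$
\phi[g;\,x\leftrightarrow T]=\sum_{j=0}^{m-1}\ \sum_{\emptyset\ne S\subsetneq T}Q^j\sigma_S(s_0).
\tag{21}
$$

For a non-final state $s=(F,v,A)$ with first edge $e=vu$, estimate $\sigma_S(s)$ as follows, using fresh randomness in each step.

1. Generate a weighted sample $(Y_1,\xi)$ for $(F-e,v,S)$. If $u\in C_v(\xi)$, return weight $0$.
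2. Generate a weighted sample $(Y_2,\zeta)$ for $(F\ominus C_v(\xi),\,u,\,T\setminus S)$.
3. Draw $\omega'\sim\phi_F$. Return the configuration $(A+e)\cup O_v(\xi)\cup\zeta$ with weight $R_e(\omega')\,t\,Y_1Y_2$.

For a final state, return weight $0$. By (3) and (F3), for every $g$, the expected value of the weight times $g$ of the returned configuration is $\sigma_S(s)$. By (F2) and (19), the weight has second moment at most

$$
4t^2\,\tau(v,S)^2\,\tau(u,T\setminus S)^2\le4\,\tau(v,T)^2 .
$$

For each triple $(j,v,S)$ with $j<m$ and $\mu_j(v)>0$, draw a state from $\eta_j$ at $v$, run this procedure, and multiply the weight by $\mu_j(v)$. By Lemma 8 and (19), each resulting weight has second moment at most $8\,\tau(x,T)^2$.

There are at most $\ell=mn2^{|T|}$ triples. Together the weighted configurations form a random measure on $2^E$. By (21), its expectation is $\phi$ restricted to $\{x\leftrightarrow T\}$. By Cauchy–Schwarz, its total mass has second moment at most $8\ell^2\tau(x,T)^2$.

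Average $8\ell^2$ independent copies of this random measure, each with its own particle system. The total mass $Y$ of the average has mean $\tau(x,T)$ and variance at most $\tau(x,T)^2$. Drawing $\omega$ from the normalised average gives a weighted sample.

Each call makes polynomially many recursive calls, and the recursion has depth at most $k$. The arithmetic can be done exactly. Indeed, the coefficients of $\widehat Q$ have a common denominator $d$ of polynomial bit length, and the masses in $\eta_j$ are integer multiples of $(Nd)^{-j}$ bounded by $2^j$. Recursion of bounded depth keeps all bit lengths polynomial. ∎

**Completing the proof of Theorem 3.** Let $\mathcal A$ be the event specified by $K$ and $\mathcal P$. Fix a partition $\Pi=\{K_1,\dots,K_r\}\in\mathcal P$ and vertices $x_i\in K_i$. Start with $F_1=E$, and for $i=1,\dots,r$ do the following.

1. Generate a weighted sample $(Y_i,\xi_i)$ for $(F_i,x_i,K_i)$.
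2. If $C_{x_i}(\xi_i)\cap K\ne K_i$, stop and set $Y_\Pi=0$.
3. Otherwise put $F_{i+1}=F_i\ominus C_{x_i}(\xi_i)$.

If the procedure does not stop early, set $Y_\Pi=\prod_iY_i$.

By repeated use of (F3), $\mathbb E Y_\Pi$ is the probability that the clusters induce exactly the partition $\Pi$ on $K$. By (F2) and then (F1),

$$
\mathbb E[Y_\Pi^2]\le2^r\prod_i\tau(x_i,K_i)^2\le2^k\,\phi(x_i\leftrightarrow K_i\text{ for all }i)^2\le2^k\phi(\mathcal A)^2 .
$$

The last inequality holds because $\mathcal P$ is closed under merging blocks.

Since $|\mathcal P|\le k^k$, the sum $\sum_{\Pi\in\mathcal P}Y_\Pi$ is an unbiased estimator of $\phi(\mathcal A)$ with second moment at most $2^kk^{2k}\phi(\mathcal A)^2$. Average $O_k(\varepsilon^{-2})$ independent copies, apply Chebyshev's inequality, and truncate the running time as in Section 5. ∎
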